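# BCFW Tilings of the Momentum Amplituhedron for Arbitrary Positive Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** BCFW cells are known to tile the momentum amplituhedron $\mathcal M_{n,k}$ when the positive external data obey further conditions that make all planar Mandelstam variables positive. We determine what happens without these conditions. The cells always map injectively and always cover $\mathcal M_{n,k}$. They tile it for all positive data if and only if $\min(k,n-k)\le 5$, so the first overlap occurs for the twelve-point N$^4$MHV geometry. The proof identifies the number of tiles over a generic point with the number of spacelike immersed discs bounded by the null polygon of momenta.

## 1 Introduction

The amplituhedron [1] turns the BCFW recursion [2] for planar $\mathcal N=4$ super Yang-Mills theory into a statement about tilings. Each term of the recursion is a cell of the positive Grassmannian [3], and the images of these cells should fill one region without overlapping. In momentum twistor space this is a theorem for every positive matrix of external data [4,5].

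The spinor helicity version, the momentum amplituhedron $\mathcal M_{n,k}$, was introduced by Damgaard, Ferro, Łukowski and Parisi [6], following a proposal of He and Zhang [7]. It is defined whenever two matrices $\Lambda^\perp$ and $\tilde\Lambda$ are positive. The authors of [6] found that planar Mandelstam variables can nevertheless become negative, and they restricted the data to prevent this. Galashin [8] proved that such restricted data exist for all $n,k$, and that BCFW cells tile the resulting geometries. Later work on related spaces keeps a hypothesis of this kind [9,10]. For the ABJM analogue, Oren-Perlstein and Tessler [9] prove injectivity and local separation without it, and state the tiling for all positive data as a conjecture.

We remove the hypothesis where this is possible, and show that it cannot be dropped anywhere else.

**Theorem.** *Let $2\le k\le n-2$, and consider the cells produced by any way of running the BCFW recursion.*

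1. *For all positive data, each cell maps injectively, and the closures of the images cover $\mathcal M_{n,k}$.*
2. *If $\min(k,n-k)\le5$, the images are pairwise disjoint for all positive data, so they tile $\mathcal M_{n,k}$.*
3. *If $\min(k,n-k)\ge6$, there is a non-empty open set of positive data for which every BCFW collection contains two cells whose images overlap in an open set.*

The tiling therefore needs no Mandelstam condition through N$^3$MHV at any multiplicity, nor in any helicity sector for $n\le 11$.

Our starting point is Galashin's picture [8], in which the momenta project to a plane polygon and a BCFW shift is a folding ray inside it. Mandelstam positivity makes this polygon simple. In general it crosses itself, and a self-crossing curve can bound two different immersed discs, as an example of Milnor shows [11]. We run the folding ray in the intrinsic metric of an immersed disc, and then decide when two suitable discs can coexist.

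Section 2 sets up the problem, states the formula counting tiles by discs, and derives parts 1 and 2. Section 3 gives examples and proves part 3. After the Conclusions and Outlook, five appendices supply the technical proofs.

## 2 The Tiling Problem

### 2.1 The Momentum Amplituhedron

We write $G_+(k,n)$ for the planes whose ordered maximal minors are all positive, and $G_\ge(k,n)$ for its closure. *Positive data* are planes $U=\Lambda^\perp\in G_+(k-2,n)$ and $W=\tilde\Lambda\in G_+(k+2,n)$. The pair $(Y,\tilde Y)$ of [6] is equivalent to the pair of two-planes

$$\Phi(C)=(\lambda,\tilde\lambda)=(C\cap U^\perp,\;C^\perp\cap W).\tag{2.1}$$

The map $\Phi$ is continuous on $G_\ge(k,n)$, and $\mathcal M_{n,k}$ is its image.

Labels are extended by $f_{i+n}=(-1)^{k-1}f_i$. We use three standard facts [3,12,13].

* **(S1)** A vector in a non-negative $d$-plane has at most $d-1$ sign changes (Gantmacher–Krein).
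* **(S2)** Non-negativity and positivity are preserved by cyclic shifts, by reversal of labels, by the *parity* map $C\mapsto\{((-1)^ig_i):g\in C^\perp\}$, and by the *bridges* $f_{i\pm1}\mapsto f_{i\pm1}+tf_i$ with $t>0$. A bridge decreases no minor.
* **(S3)** Given a positroid cell without loops or coloops, every point of $G_+(k,n)$ arises from a point of that cell by a sequence of bridges $f_{i+1}\mapsto f_{i+1}+tf_i$.

Following [8], we regard real spinors as complex numbers, with arguments $\theta_i=\arg\lambda_i$ and $\phi_i=\arg\tilde\lambda_i$. Momentum-conserving spinors $\kappa=(\lambda,\tilde\lambda)$ are *admissible of type $(n,k)$* if the arguments can be chosen so that

$$a_i=\theta_{i+1}-\theta_i\in(0,\pi),\qquad b_i=\pi-(\phi_{i+1}-\phi_i)\in(0,\pi),\tag{2.2}$$

$$\sum_{i=1}^n a_i=(k-1)\pi,\qquad \sum_{i=1}^n b_i=(n-k-1)\pi .\tag{2.3}$$

These are the sign-flip conditions of [6,7], with nothing required of the multi-particle Mandelstam variables. For type $(3,1)$ we instead set all $a_i=0$, and for type $(3,2)$ all $b_i=0$. In every case the admissible spinors form a manifold of dimension $4n-4$. Parity acts by $(\lambda_i,\tilde\lambda_i)\mapsto(-1)^i(\overline{\tilde\lambda_i},\overline{\lambda_i})$ and exchanges $a_i$ with $b_i$.

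We call $C$ *compatible* with $\kappa$ if $\lambda\subset C\subset\tilde\lambda^\perp$. We call $C$ *regular* if cyclically adjacent columns are independent both in $C$ and in $C^\perp$. The next lemma is essentially contained in [6,8], and Appendix A recalls its proof.

**Lemma 1.** *(a) For positive data and regular $C\in G_\ge(k,n)$, the planes $\Phi(C)$ have admissible bases. (b) For admissible $\kappa$ with $n\ge4$ there are positive data with $\lambda\perp U$ and $\tilde\lambda\subset W$.*

For the data in (b), the fibre of $\Phi$ over $\kappa$ consists of all non-negative planes compatible with $\kappa$.

### 2.2 BCFW Cells

Fix $2\le j\le n-2$, and put $n_L=j+1$, $n_R=n-j+1$ and $k_L+k_R=k+1$. The *allowed types* are

$$(n_L,k_L)=(3,1)\ \text{ or }\ 2\le k_L\le n_L-2,\qquad (n_R,k_R)=(3,2)\ \text{ or }\ 2\le k_R\le n_R-2 .$$

The amalgamation of two planes of these types is

$$C_L\star C_R=\{f:\ (f_1,\dots,f_j,f_*)\in C_L,\ (f_*,f_{j+1},\dots,f_n)\in C_R\ \text{for some } f_*\}.$$

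Let $B_t$ be the bridge $f_1\mapsto f_1+tf_0$. For $n=3$, a *BCFW collection* consists of the top cell. For $n\ge4$, we choose collections on both sides for each pair of allowed types, and take all the cells

$$\sigma=\{B_t(C_L\star C_R):\ t>0,\ C_L\in\sigma_L,\ C_R\in\sigma_R\}.\tag{2.4}$$

Cyclic shifts and parity may be applied at any stage. These are the usual $(2n-4)$-dimensional BCFW positroid cells [3].

The plane $B_t\hat C$ is compatible with $\kappa$ exactly when $\hat C$ is compatible with the shifted spinors

$$\hat\lambda_1=\lambda_1-t\lambda_0,\qquad \hat{\tilde\lambda}_0=\tilde\lambda_0+t\tilde\lambda_1 .\tag{2.5}$$

The shift replaces $U$ and $W$ by their images under the bridge $f_0\mapsto f_0+tf_1$. The data therefore stay positive.

A *splitting* of $\kappa$ is a choice of $t>0$, $j$ and $(\lambda_*,\tilde\lambda_*)$ such that

$$\kappa_L=(\hat\lambda_1,\dots,\lambda_j,\lambda_*;\ \tilde\lambda_1,\dots,\tilde\lambda_j,\tilde\lambda_*),\qquad \kappa_R=(\lambda_*,\lambda_{j+1},\dots,\lambda_n;\ -\tilde\lambda_*,\tilde\lambda_{j+1},\dots,\hat{\tilde\lambda}_n)$$

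are admissible of allowed types. We identify $(\lambda_*,\tilde\lambda_*)$ with $(c\lambda_*,\tilde\lambda_*/c)$ for $c>0$. Let $T_\sigma$ be the set of admissible spinors compatible with some point of $\sigma$. Appendix B proves the following.

**Lemma 2.** *The points of the cell (2.4) are regular. An admissible $\kappa$ lies in $T_\sigma$ if and only if it has a splitting with $\kappa_L\in T_{\sigma_L}$ and $\kappa_R\in T_{\sigma_R}$. This splitting and the compatible point of $\sigma$ are unique, and $T_\sigma$ is open.*

By Lemmas 1 and 2, $\Phi$ is injective on $\sigma$ for all positive data. Its image is the part of $T_\sigma$ with $\lambda\perp U$ and $\tilde\lambda\subset W$. Moreover, the number $N(\kappa)$ of cells in the collection with $\kappa\in T_\sigma$ obeys

$$N(\kappa)=\sum_{\text{splittings}}N(\kappa_L)\,N(\kappa_R).\tag{2.6}$$

### 2.3 Counting Tiles by Discs

Define dual points by $x_i-x_{i-1}=\lambda_i\otimes\tilde\lambda_i$, and write them as $x_i=(z_i,w_i)\in\mathbb C^2$, where

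$$z_i-z_{i-1}=\overline{\lambda_i}\,\tilde\lambda_i,\qquad w_i-w_{i-1}=\lambda_i\tilde\lambda_i .$$

The quadratic form is $Q(x)=\det x=\tfrac14(|z|^2-|w|^2)$, and the planar Mandelstam variables are $s_{ij}=Q(x_j-x_i)$. The points $z_i$ form a closed polygon, possibly self-crossing. Its angles are $\alpha_i=a_i+b_i\in(0,2\pi)$, and $\sum(\pi-\alpha_i)=2\pi$.

A *filling* of such a polygon is a disc $D$, glued from finitely many Euclidean triangles, with a continuous map $z:D\to\mathbb C$. The map must be an orientation-preserving isometry on each triangle, and its restriction to $\partial D$ must trace the polygon. We identify fillings related by an isometry that preserves the labels.

The total angle at an interior point is a positive multiple of $2\pi$. At a boundary point it is the angle of the polygon plus a non-negative multiple of $2\pi$. The Gauss–Bonnet formula forces all these angles to be minimal. Thus $z$ is an immersion and $D$ has the angles $\alpha_i$.

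In its path metric $d$, the disc is a CAT(0) space [14]. Geodesics are unique. A polygonal path is a geodesic exactly when it bends only at vertices of the polygon, with angle at least $\pi$ measured inside $D$. Two points are *visible* from each other if their geodesic is straight.

Extend $w$ affinely along the edges. We call $D$ *spacelike* if

$$|w(p)-w(q)|\le d(p,q)\qquad\text{for all }p,q\in\partial D .\tag{2.7}$$

**Lemma 3.** *A filling of a polygon with null edges is spacelike if and only if $s_{ij}\ge0$ for all visible pairs of vertices.*

The proof is in Appendix C. Mandelstam variables of invisible pairs are free to be negative.

Gluing spacelike discs along edges, so as to form a disc, preserves (2.7), because a path can be cut into parts lying in single pieces. A *null triangle*, on which $w$ is an isometry, is spacelike.

The shift (2.5) moves only $x_0$, along the ray $x_0(t)=x_0+t\,\lambda_0\otimes\tilde\lambda_1$. In the $z$-plane this ray divides $\alpha_0$ into $a_0$ and $b_0$. It sweeps out two positively oriented null triangles,

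$$\Delta_+=(x_0,x_1,x_0(t)),\qquad \Delta_-=(x_{-1},x_0,x_0(t)).$$

A splitting together with spacelike fillings of its halves therefore gives a spacelike filling

$$D=D_L\cup D_R\cup\Delta_+\cup\Delta_- .\tag{2.8}$$

Appendix D shows that, generically, every spacelike filling arises in exactly one such way. This yields our counting formula.

**Proposition 4.** *For generic admissible $\kappa$, the number $N(\kappa)$ equals the number of spacelike fillings. The generic set is invariant under $GL^+(2)\times GL^+(2)$, and its complement is semialgebraic of lower dimension.*

### 2.4 Covering

We first show that an admissible $\kappa$ compatible with some $C\in G_+(k,n)$ has a spacelike filling. By (S3), $C$ is obtained by bridges from a point of a BCFW cell $\sigma$, and by (S2) all the intermediate planes are regular.

Choose positive data by Lemma 1(b), and remove the bridges one at a time. The data stay positive, so Lemma 1(a) shows that the spinors stay admissible. Their orientations do not change, because (2.5) preserves $\langle01\rangle$ and $[01]$. We end in $T_\sigma$, where Lemma 2 and (2.8) give a spacelike filling by induction. Restoring each bridge attaches two null triangles, and we obtain a spacelike filling for $\kappa$.

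Now fix any positive data and any $C\in G_+(k,n)$, and let generic spinors $\kappa^{(m)}$ tend to $\Phi(C)$. For large $m$ they are compatible with positive planes close to $C$, so they have spacelike fillings. By Proposition 4, a subsequence is compatible with points of a single cell $\sigma$ of the collection. A limit point $C'\in\overline\sigma$ is compatible with $\Phi(C)$, so $\Phi(C')=\Phi(C)$. Taking closures proves part 1 of the Theorem.

### 2.5 Disjointness

A *hook* is a sequence of consecutive edges along which the polygon turns, in total, clockwise by at least $\pi$. The following planar statement is proved in Appendix E.

**Lemma 5.** *A polygon with two different fillings has two hooks with no common edge.*

Suppose that the images of two cells meet. Then $T_\sigma\cap T_{\sigma'}$ is open and non-empty, so it contains a generic $\kappa$. By Proposition 4 and Lemma 5, the polygon has two disjoint hooks after *every* $GL^+(2)$ transformation of $\lambda$.

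Choose a direction $\mu$ different from all $\theta_i$ modulo $\pi$. Contract the $\lambda$-plane in this direction by a factor $\varepsilon\to0$. The turning from edge $i$ to edge $j$ is $(\phi_j-\phi_i)-(\theta_j-\theta_i)$, and under the contraction it tends to

$$\phi_j-\phi_i-\pi\nu_{ij},\qquad \nu_{ij}=\#\big((\mu+\pi\mathbb Z)\cap(\theta_i,\theta_j)\big).$$

Some fixed pair of disjoint arcs are hooks along a sequence $\varepsilon\to0$. Each of them satisfies

$$0<\phi_j-\phi_i\le\pi(\nu_{ij}-1),\tag{2.9}$$

so each has $\nu_{ij}\ge2$. One period contains only $k-1$ points of $\mu+\pi\mathbb Z$. Hence $k\ge5$.

Suppose $k=5$. Then each hook contains exactly two consecutive points of $\mu+\pi\mathbb Z$, and by (2.9) $\phi$ increases by at most $\pi$ along it. Let $F$ be the increasing piecewise linear function with $F(\theta_i)=\phi_i$. It satisfies $F(\mu+4\pi)=F(\mu)+6\pi$. Put

$$h(\mu)=F(\mu+\pi)-F(\mu)+F(\mu+3\pi)-F(\mu+2\pi).$$

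The two hooks give $h(\mu)\le2\pi$ or $h(\mu+\pi)\le2\pi$. Since $h(\mu)+h(\mu+\pi)=6\pi$, it follows that $|h(\mu)-3\pi|\ge\pi$. By continuity this holds for all $\mu$. But $h-3\pi$ changes sign under $\mu\to\mu+\pi$, so it must vanish somewhere, a contradiction.

An overlap therefore requires $k\ge6$. By parity it also requires $n-k\ge6$. This proves part 2.

## 3 Examples

### 3.1 NMHV$_6$ Amplitude

We first illustrate that part 2 reaches beyond Mandelstam positivity. Take

$$U=(1,5,1,1,1,1),\qquad W^\perp=(1,-5,1,-1,1,-1),$$

and the non-negative plane $C$ with rows $e_1+e_6$, $e_2-e_5$, $e_3+e_4$. Equation (2.1) gives

$$\langle12\rangle=\langle23\rangle=[12]=[23]=1,\qquad\langle13\rangle=-2,\qquad[13]=2 .$$

Thus $s_{03}=1+1-4<0$, and the same sign holds for nearby positive $C$. The three BCFW cells still tile this geometry.

If instead all $s_{ij}$ of non-adjacent vertices are positive, the polygon is simple, because $Q(x(p)-x(q))$ is affine in each of $p,q$ along the edges. A simple polygon has only one filling. In this case Proposition 4 reduces to the disjointness proved in [8].

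### 3.2 N$^4$MHV$_{12}$ Amplitude

**Spinors from weighted polygons.** Take a plane polygon with vertices $y_i$, edges $E_i=y_i-y_{i-1}$, total turning $2\pi$ and $k-1$ reflex vertices. Give its vertices weights $m_i$, positive at convex vertices and negative at reflex ones, with

$$\sum m_i=0,\qquad \sum m_iy_i=0.\tag{3.1}$$

Such weights describe infinitesimal motions of a polygonal linkage, as in the theory of expansive motions [15]. Put $c_{i+1}=c_i+m_i$, and choose signs with $\eta_{i+1}=\eta_i\operatorname{sign}m_i$. For $\varepsilon>0$ set

$$\lambda_i=\eta_i(1+\mathrm i\varepsilon c_i),\qquad \tilde\lambda_i=\eta_iE_i .\tag{3.2}$$

Momentum is conserved by (3.1). We have $\langle i\,i+1\rangle=\varepsilon|m_i|$ and $[i\,i+1]=|\det(E_i,E_{i+1})|$. Each reflex vertex adds $\pi$ to both windings, so the spinors are admissible of type $(n,k)$. Their $z$-polygon tends to $y$ as $\varepsilon\to0$. Summation by parts gives

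$$s_{ij}=\varepsilon\,\Sigma_{ij},\qquad \Sigma_{ij}=\det(M_{ij},\,y_j-y_i),\qquad M_{ij}=\sum_{i<v<j}m_v(y_v-y_i).\tag{3.3}$$

We need a dodecagon with five reflex vertices and two fillings, such that $\Sigma_{ij}>0$ for all non-adjacent pairs visible in either filling.

**An auxiliary decagon.** The following points and weights satisfy (3.1).

| $i$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|---|---|---|
| $y_i$ | (0,−1) | (1,2) | (−3,0) | (2,−3) | (1,−2) | (0,1) | (−1,3) | (1,−9) | (1,9) | (−1,−3) |
| $m_i$ | −7 | 10 | 21 | 98 | −137 | −7 | 7 | 4 | 4 | 7 |

We glue two discs from triangles, listed here with twice their signed areas:

$$D:\quad 015\,(2),\ 125\,(2),\ 245\,(10),\ 234\,(2),\ 056\,(2),\ 067\,(4),\ 078\,(18),\ 089\,(8);$$

$$D':\quad 012\,(10),\ 024\,(2),\ 234\,(2),\ 045\,(2),\ 567\,(8),\ 578\,(18),\ 589\,(4),\ 059\,(2).$$

All triangles are positively oriented. The next table gives the directions from vertices 0 and 5 to their neighbours, followed continuously through each disc and rounded to degrees.

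| disc, vertex | neighbour: direction |
|---|---|
| $D$, 0 | 1: 72°, 5: 90°, 6: 104°, 7: 277°, 8: 444°, 9: 603° |
| $D$, 5 | 6: 117°, 0: 270°, 1: 405°, 2: 558°, 4: 648° |
| $D'$, 0 | 1: 72°, 2: 162°, 4: 315°, 5: 450°, 9: 603° |
| $D'$, 5 | 6: 117°, 7: 276°, 8: 443°, 9: 616°, 0: 630°, 4: 648° |

In both discs the angles at 0 and 5 lie between $2\pi$ and $3\pi$. We will resolve these two corners below. Vertex 4 is reflex, and the other seven vertices are convex.

Both discs are CAT(0). The table shows that the following paths have inner angles greater than $\pi$ and are not straight, so they are bent geodesics.

* In $D$: 1–5–4; 6–0–9; $i$–5–6 for $i=1,2,4$; and 1–0–$j$, 2–5–0–$j$, 4–5–0–$j$ for $j=7,8,9$.
* In $D'$: 1–0–4; 6–5–9; $i$–0–9 for $i=1,2,4$; and 4–5–$j$, 1–0–5–$j$, 2–0–5–$j$ for $j=6,7,8$.

Each path starting at 4 remains a geodesic when the edge 3–4 is put in front of it. Indeed, the angle 3–4–5 is reflex, and in $D'$ the angle 3–4–0 equals $\pi$.

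Consequently, a visible non-adjacent pair either contains 0 or 5, or is one of $13,24,68,79$. For the last four pairs $\Sigma_{ij}>0$, because the middle weight has the sign of the turn. For the others, (3.3) gives:

| $j$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|
| $M_{0j}$ | (10,30) | (−53,51) | (143,−145) | (6,−8) | (6,−22) | (−1,6) | (3,−26) |
| $\Sigma_{0j}$ | 100 | 4 | 2 | 12 | 2 | 2 | 56 |

| $j$ | 7 | 8 | 9 | 0 | 1 | 2 | 3 |
|---|---|---|---|---|---|---|---|
| $M_{5j}$ | (−7,14) | (−3,−26) | (1,6) | (−6,−22) | (−6,−8) | (4,2) | (−59,−19) |
| $\Sigma_{5j}$ | 56 | 2 | 2 | 12 | 2 | 2 | 274 |

All these values are positive. The two discs have different values of $d(1,5)$: this pair is visible in $D$, while its geodesic in $D'$ is 1–0–5.

**The dodecagon.** At $y=y_0$ and at $y=y_5$, let $E,E'$ be the incoming and outgoing edges. In both cases $\det(E,E')=1$. Replace $y$ by the two consecutive vertices $y+\delta E$ and $y-\delta E'$, with $\delta>0$ small. Both new vertices are reflex.

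In the corner of angle $\alpha\in(2\pi,3\pi)$, the triangle $(y,\,y-\delta E',\,y+\delta E)$ occupies the directions from $\pi$ to $\alpha-\pi$, measured from $E'$. Remove this triangle and separate $y$ into two boundary points of angle $\pi$. The discs become fillings of one dodecagon with five reflex vertices.

Give each new vertex the weight $-7/2$, and restore (3.1) by changing the weights of three non-collinear vertices by $O(\delta)$. Distances and the $\Sigma_{ij}$ change by $O(\delta)$. Hence the fillings stay different, and invisible pairs stay invisible. A visible non-adjacent pair either tends to one of the pairs checked above, or is two steps apart, in which case $\Sigma_{ij}>0$ automatically. This is the required dodecagon.

For small $\varepsilon$, both fillings deform to the $z$-polygon of (3.2), and to all nearby polygons, by moving the vertices of their triangles. Distances vary continuously, so no new visible pairs appear. By Lemma 3, an open set of admissible spinors of type $(12,6)$ has two different spacelike fillings.

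### 3.3 Higher Multiplicities

Insert a soft particle $s$ between 0 and 1. Take $\lambda_s=p\lambda_0+q\lambda_1$ with $p,q>0$, and a small $\tilde\lambda_s$ whose direction lies strictly between $\tilde\lambda_0$ and $\tilde\lambda_1$. Replace

$$\tilde\lambda_0\to\tilde\lambda_0-p\tilde\lambda_s,\qquad \tilde\lambda_1\to\tilde\lambda_1-q\tilde\lambda_s .$$

The result is admissible of type $(n+1,k)$. This operation adds four parameters and has a continuous inverse, so it takes open sets to open sets.

The vertex $x_0$ is replaced by $x'=x_0-p\lambda_0\otimes\tilde\lambda_s$ and $x''=x_0+q\lambda_1\otimes\tilde\lambda_s$. Any spacelike filling extends by the three positively oriented null triangles

$$(x_{-1},x',x_0),\qquad(x',x'',x_0),\qquad(x_0,x'',x_1).$$

Different fillings have different extensions, since each added triangle is recovered as the unique lift of a plane triangle along its boundary edge.

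Together with parity, this gives an open set with two spacelike fillings whenever $k\ge6$ and $n-k\ge6$. Choose $\kappa$ in this set, generic for all of the finitely many BCFW collections. Proposition 4 gives $N(\kappa)\ge2$ for each of them.

Lemma 1(b) now provides positive data for which $\Phi(C)=\Phi(C')$, with $C$ and $C'$ in different cells $\sigma,\sigma'$. Since $T_\sigma\cap T_{\sigma'}$ is open, the overlap survives small changes of $C$ and of the data. This proves part 3.

## 4 Conclusions and Outlook

Positivity of $\Lambda^\perp$ and $\tilde\Lambda$ always gives injectivity and covering. It guarantees disjointness exactly when $\min(k,n-k)\le5$. For generic kinematics, the multiplicity of the covering counts immersed discs, and so it does not depend on how the recursion is run.

These are statements about tilings. They do not make the canonical form finite inside $\mathcal M_{n,k}$ when a Mandelstam variable changes sign, so we do not claim that such spaces are positive geometries.

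Two questions remain. For $k,n-k\ge6$, one would like explicit inequalities on the data that describe when no overlap occurs. One can also ask whether polygons with two fillings give overlaps in the ABJM amplituhedron, which would bear on the conjecture stated in [9].

## A Positive Data

*Proof of Lemma 1(a).* By [6, Appendix B], up to a common factor,

$$\langle pq\rangle=\sum_{|J|=k-2}(J)_U\,(J\,p\,q)_C ,\tag{A.1}$$

where round brackets denote minors. For $q=p+1$ all terms are non-negative, and one is positive if columns $p,p+1$ of $C$ are independent. The winding $\sum a_i$ is therefore continuous on regular planes, and it is a multiple of $\pi$. On $G_+(k,n)$ it equals $(k-1)\pi$, by the count of $k-2$ sign flips in [6, Section 2.2]. The same value holds in the limit. Parity gives the statement for $\tilde\lambda$.

*Proof of Lemma 1(b).* The numbers $\psi_i=\phi_i/(k+1)$ satisfy $\psi_1<\dots<\psi_n<\psi_1+\pi$. Let $W$ have the rows

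$$\big(|\tilde\lambda_i|\cos^{k+1-r}\psi_i\,\sin^r\psi_i\big)_{i=1}^n,\qquad r=0,\dots,k+1 .$$

Its maximal minors are positive multiples of products of $\sin(\psi_j-\psi_i)$ with $i<j$, so they are positive. It contains $\tilde\lambda$ by de Moivre's formula. Parity gives $U$. ∎

## B Proof of the Recursion for Tiles

We prove Lemma 2 by induction on $n$. Parity commutes with amalgamation. Combined with the reflection $i\mapsto1-i$, it preserves the construction (2.4), while exchanging $L$ with $R$ and $\lambda$ with $\tilde\lambda$. We call this the mirror symmetry. Note that $k_R\ge2$ always holds, and put $\hat C=C_L\star C_R$.

**Regularity.** The plane $\hat C$ projects onto both $C_L$ and $C_R$. Adjacent columns on a side $X$ with $k_X\ge2$ are therefore independent. So are the pairs $(j,j+1)$ and $(n,1)$, because $f_{j+1}$ or $f_n$ can be changed with $f_*$ fixed. If $k_L=1$, the bridge makes the remaining pair $(1,2)$ independent, and by (S2) it spoils no other pair. The mirror symmetry handles $C^\perp$.

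**Existence of a splitting.** A splitting with compatible $C_L,C_R$ clearly gives a compatible $B_t\hat C$. Conversely, let $B_t\hat C$ be compatible with $\kappa$. The definition of $\star$ and its parity image supply $\lambda_*,\tilde\lambda_*$ such that $C_L,C_R$ are compatible with $\kappa_L,\kappa_R$. We must show that these are admissible. By the mirror symmetry it suffices to treat the $\lambda$'s.

By Lemma 1(b), $\hat\lambda$ is orthogonal to a positive $(k-2)$-plane. The Cauchy–Binet formula then shows that no non-zero vector of $\hat\lambda$ lies in a non-negative $(k-2)$-plane. Also, (A.1) and $\langle0\hat1\rangle>0$ show that all adjacent brackets of $\hat\lambda$ are positive, except for $\langle\hat12\rangle=0$ when $k_L=1$.

Suppose that, on a side with $k_X\ge2$, the bracket of $*$ with a neighbouring leg vanishes. Then some non-zero $f\in\hat\lambda$ vanishes at both of these legs. The conditions involve only end coordinates, so they cut out non-negative subspaces of $C_L$ and $C_R$. Their direct sum is a non-negative plane of dimension $k_L+k_R-3=k-2$ containing $f$, which is impossible. In particular $\lambda_*\ne0$. If $k_L=1$, the three left spinors are positive multiples of $\lambda_*$.

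Let $\ell_X$ be the sum of the unsigned angles between cyclically consecutive $\lambda$'s on side $X$. Then $\ell_X/\pi$ is the average over $\mu$ of the number of sign changes per period of $\operatorname{Im}(e^{-\mathrm i\mu}\lambda_i)$. This number is at most $k_X$ by (S1), and it has the parity of $k_X-1$. Hence $\ell_X\le(k_X-1)\pi$.

The winding of $\hat\lambda$ is $(k-1)\pi$, so the triangle inequality for angles gives

$$(k-1)\pi\le\ell_L+\ell_R\le(k_L+k_R-2)\pi=(k-1)\pi .$$

Equality places $\lambda_*$ between $\lambda_j$ and $\lambda_{j+1}$, and $(-1)^{k_L-1}\lambda_*$ between $\lambda_0$ and $\hat\lambda_1$. All steps on both sides are therefore counterclockwise, with the required windings.

**Uniqueness and openness.** For a splitting,

$$Q(x_0(u)-x_j)=(u-t)\,\langle *\,0\rangle[*\,1],$$

and both brackets are non-zero for allowed types. So $j$ determines $t$ as a simple root. The null vector $x_0(t)-x_j$ and the condition $\langle*\,j+1\rangle>0$ determine $(\lambda_*,\tilde\lambda_*)$ up to positive rescaling. By induction $C_L$ and $C_R$ are determined, and the rescaling does not affect their amalgamation.

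The root and all strict inequalities persist when $\kappa$ varies slightly. For $j=2$ the equation for $t$ is $\langle\hat12\rangle[12]=0$, so the left side remains of type $(3,1)$. The case $j=n-2$ is its mirror image. Openness follows by induction. ∎

## C Spacelike Fillings

*Proof of Lemma 3.* Necessity is immediate. For sufficiency, cut a geodesic into pieces of edges and *chords*, meaning segments that meet $\partial D$ only at their ends. It suffices to prove $Q\ge0$ on chords.

First consider a chord from a vertex $v$ to an interior point $p$ of an edge $e$. For fixed $e$, we use induction on the distance from $z_v$ to the line of $e$. Slide $p$ along $e$ in either direction, until $p$ is a vertex or the segment meets another vertex. Since $e$ is null, $Q(x(p)-x_v)$ is affine in $p$, so only the two extreme positions need checking.

At an extreme position, the segment consists of segments between visible vertices and at most one chord $v'p$, with $v'$ closer to the line of $e$. The triangle inequality gives (2.7) for the whole segment.

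For a general chord, slide one end in the same way. The extreme segments then break into pieces that each have a vertex as an endpoint. ∎

**Corners.** Consider a corner of angle $\alpha$ whose first side leaves in the direction $\rho\otimes\tilde\rho$. Call $(a,b)$ an *angle pair* if $a+b=\alpha$ and the second side leaves in the direction $e^{-\mathrm ia}\rho\otimes e^{\mathrm ib}\tilde\rho$. Equivalently, $b-a$ is the rotation angle of $w$ modulo $2\pi$. The numbers $(a_i,b_i)$ of (2.2) form an angle pair.

We use two properties.

* **(C1)** Every corner of a spacelike filling has an angle pair with $a,b\ge0$. Indeed, (2.7) near the corner says that the angle between the two $w$-directions is at most $\alpha$.
* **(C2)** If an angle pair has $a,b<\pi$, then no other pair for that corner is non-negative. Indeed, two pairs differ by an integer multiple of $(\pi,-\pi)$.

## D Proof of the Counting Formula

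For $n=3$ both numbers in Proposition 4 equal one. For $n\ge4$ we impose two conditions.

* **(G1)** $s_{ij}\ne0$ for all non-adjacent $i,j$.
* **(G2)** The affine functions $t\mapsto Q(x_0(t)-x_j)$, for $2\le j\le n-2$, have pairwise no common root.

We show that (2.8) is then a bijection from triples (splitting, $D_L$, $D_R$) to spacelike fillings.

Let $D$ be a spacelike filling. Lift the ray $z_0(t)$ to a segment $\gamma(t)$ in $D$, which starts at vertex 0 and first returns to the boundary at $t_{\max}$. Call a path *tight* if the change of $w$ between its ends has modulus equal to its length. Let $t_*$ be the first time at which the geodesic from $\gamma(t)$ to some vertex $j\notin\{0,\pm1\}$ is tight, using the value $w_0(t)$ at $\gamma(t)$. If there is no such time, put $t_*=t_{\max}$.

**Step 1: $t_*>0$.** A tight geodesic between vertices consists of null segments between vertices, which are edges by (G1). Two consecutive edges through $v$ cannot form a tight path, since $s_{v-1,v+1}>0$. So no geodesic in question is tight at $t=0$.

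For $t\le t_*$ we now have

$$|w_0(t)-w_j|\le d(\gamma(t),j)\quad\text{for every vertex }j.\tag{D.1}$$

For $j=0,\pm1$ this holds because $x_0(t)-x_j$ is null.

**Step 2: the ray and the triangles fit inside $D$.** We use the equality case of the triangle inequality. If a point lies on a straight segment with null-separated ends, and obeys the inequality (2.7) with both ends, then its $x$ lies on the null segment joining them.

Suppose $t_*=t_{\max}$. Then (D.1) puts $x_0(t_*)$ on an edge $[x_{i-1},x_i]$.

* The ray does not return to edges 0 and 1.
* Edge 2 is impossible, because $x_1-x_0(t)=\hat\lambda_1\otimes\tilde\lambda_1$ is non-zero and $[12]\ne0$. Edge $n-1$ is the mirror case.
* Every other edge is excluded by (G2).

Hence $t_*<t_{\max}$.

The segment from $\gamma(t)$ to vertex 1 sweeps out a copy of $\Delta_+$ in $D$ until it meets another vertex $v$. If this happened for $0<t\le t_*$, then $x_v-x_1$ would be a multiple of $\hat\lambda_1\otimes\tilde\lambda_1$. By (G1), $v$ would be 0 or 2, contradicting $\langle01\rangle\neq0$ or $[12]\ne0$.

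So $\Delta_+$, and likewise $\Delta_-$, lie in $D$ at time $t_*$, on opposite sides of $\gamma$. Removing them leaves a disc $\hat D$. Let $\epsilon$ and $\epsilon'$ be their angles at vertices $1$ and $-1$. The corners of $\hat D$ at $-1$, $\gamma(t_*)$ and $1$ have the angle pairs

$$(a_{-1},\,b_{-1}-\epsilon'),\qquad(a_0+\epsilon,\,b_0+\epsilon'),\qquad(a_1-\epsilon,\,b_1).\tag{D.2}$$

All entries are less than $\pi$.

**Step 3: there is a null chord.** Let $v$ be the first vertex on a tight geodesic from $\gamma(t_*)$ to a vertex outside $\{0,\pm1\}$. By (D.1), all its pieces are tight. If $v\in\{0,\pm1\}$, then (G1) forces the geodesic to continue along an edge.

It cannot continue along edge 0 or 1, since its inner angle at $v$ would be an angle of $\Delta_\pm$. If it continued from 1 to 2, tightness would give $\langle\hat12\rangle[12]\le0$, that is, $a_1-\epsilon\le0$. Its inner angle would then be at most $b_1<\pi$, again impossible. The case $v=-1$ is the mirror image.

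So $v\notin\{0,\pm1\}$, and we rename it $j$. The segment from $\gamma(t_*)$ to $j$ is null. It cannot enter $\Delta_\pm$, because it would then end on edge 0 or 1. It therefore cuts $\hat D$ into two discs $D_L,D_R$. Both are spacelike, by (D.1) and Lemma 3.

**Step 4: the halves are admissible.** By (C1), every corner of $D_L$ and $D_R$ has a non-negative angle pair. By (C2), at uncut corners these are the pairs in (2.2) and (D.2). At the two cut corners they add up to those pairs. Thus all entries lie in $[0,\pi)$.

Choose the sign of $\lambda_*$ so that it lies between $\lambda_j$ and $\lambda_{j+1}$. The $a$'s on side $X$ add up to a multiple of $\pi$, which we call $(k_X-1)\pi$. Additivity gives $k_L+k_R=k+1$, and Gauss–Bonnet gives the required sum of the $b$'s.

The Mandelstam variable across a corner is a positive multiple of $\sin a\sin b$. On a side with at least four vertices it is non-zero, by (G1) and (G2), so all entries are positive. If $n_L=3$, then $b_1>0$ forces type $(3,1)$. If $n_R=3$, then $a_{-1}>0$ forces type $(3,2)$. We have found a splitting, and $D$ has the form (2.8).

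**Step 5: the decomposition is unique.** Suppose $D$ was glued from a splitting with parameter $t$. Then (2.7) holds on the union of the boundaries of the four pieces, and $t_*\le t$.

Suppose $t_*<t$. The vertex $j$ of Step 3 is visible from $\gamma(u)$ for all $u$ near $t_*$. The affine function $Q(x_0(u)-x_j)$ is therefore non-negative on both sides of its zero $t_*$. It must vanish identically, contradicting (G1). Hence $t=t_*$. Condition (G2) now determines $j$, and cutting determines $D_L$ and $D_R$.

**Genericity.** Call $\kappa$ generic if (G1) and (G2) hold and both halves of every splitting are generic. Three-point spinors are always generic. This condition is semialgebraic, and invariant under $GL^+(2)\times GL^+(2)$ and positive little-group rescalings.

Condition (G1) is ordinary kinematic genericity. To see that (G2) cannot fail on an open set, assume (G1) and let $X=x_0(t)$ be null-separated from $x_j$ and $x_{j'}$. Move $x_{j'}$ on the quadric surface of points null-separated from both of its neighbours. This leaves $X$ fixed. The only points null-separated from an open part of this quadric are the two neighbours themselves. But $X$ is not one of them, because it is null-separated from $x_0$ and differs from $x_{\pm1}$.

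Finally, pairs $(\kappa_L,\kappa_R)$ with matching $*$ spinors, modulo rescaling and together with $t$, form a space of dimension

$$(4n_L-4)+(4n_R-4)-4-1+1=4n-4 .$$

The group $GL^+(2)\times GL^+(2)$ acts transitively on the possible $*$ spinors, so matching always removes four dimensions. By induction, pairs with a non-generic half form a subset of lower dimension, and so does its image among the $\kappa$'s.

For generic $\kappa$, the number of spacelike fillings thus obeys the recursion (2.6). It is also unchanged by cyclic shifts and parity. Proposition 4 follows by induction. ∎

## E Polygons with Two Fillings

In this appendix, points with angle $\pi$ are not counted as vertices. A *reflex chain* is a maximal run of consecutive reflex vertices, together with their incident edges. Different reflex chains have no common edge.

**A polygon with at most one reflex chain has at most one filling.** We use induction on the number of reflex vertices. If there are none, all geodesics are straight. Then $z$ is injective, and the filling is the convex region bounded by the polygon.

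Otherwise let $r$ be the first vertex of the chain. In a filling $D$, prolong the edge entering $r$ until it meets the boundary at $q$. This cuts $D$ into $D_1$, containing the boundary arc from $r$ to $q$, and $D_2$, containing the arc from $q$ to $r$.

By Gauss–Bonnet, $D_1$ has at least three convex corners. So a convex vertex of the original polygon lies strictly between $r$ and $q$, and all the other reflex vertices precede it. It follows that $D_2$ has no reflex corner and is convex.

The point $q$ is therefore the first return of the boundary, followed backwards from $r$, to the line of the prolonged edge. Hence $D_2$ and the boundary of $D_1$ do not depend on the filling. The polygon bounding $D_1$ has fewer reflex vertices, and they are still consecutive. Its filling is unique by induction.

**Proof of Lemma 5.** We use induction on the number of vertices. A polygon with two fillings has at least two reflex chains. If every reflex chain turns by at least $\pi$, we are done.

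Otherwise some reflex chain turns by less than $\pi$. Together with the segment joining its ends, it bounds a convex region on its outer side. Attach this region to both fillings. The two ends were convex vertices and each gains an angle less than $\pi$, so the new angles are still below $2\pi$. The two fillings remain different, since the attached region is recovered as its unique lift along the new edge.

The new polygon has fewer vertices, so it has two hooks with no common edge. The direction of the new edge lies between those of the first and last edges of the chain. If one of the hooks contains the new edge, replace that edge by the whole chain. This does not decrease the clockwise turning, and it keeps the two hooks disjoint. ∎
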